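\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}

\title{Derandomizing stochastic linear and semidefinite programs: a bounded independence approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The expected optimal value of a linear or semidefinite program with independent random data is shown to be nearly determined by the low-order marginals of the data.
For a program of size $m$ with a Lipschitz value function, independence of order $O(\eps^{-3/2}\log^4(m/\eps))$ gives normalized error $\eps$, whatever the number of random inputs.
For Gaussian data it is enough to match moments up to that order.
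Polynomial dependence on $1/\eps$ and $\log m$ is necessary.
Deterministic quasi-polynomial approximation schemes follow for two-stage stochastic programs, for the expected duration of a project, and for the mean width of a polytope given by inequalities.
The result is also applied to exhibit explicit matroids whose polytopes have no small semidefinite description.
\end{abstract}

\section{Introduction}

This paper connects two subjects that have grown up separately, optimization with random data and the theory of bounded independence.
Both replace a product distribution by a short list of scenarios.
In the first subject the list is usually drawn at random, and it works for any Lipschitz objective.
In the second the list is explicit, but it is known to work only for rather simple functions.
We ask whether an explicit short list works for the optimal value of every linear or semidefinite program.
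We first recall what is known on each side.

Computing the expected value of a linear program with independent random data is \#P-hard \cite{DS,HKW}, even for longest paths in an acyclic network \cite{Hag}.
Monte Carlo sampling gives moderate accuracy in polynomial time \cite{SN}.
Scenarios chosen to match a few moments are a popular substitute \cite{HW}, but convexity alone cannot justify them.
Indeed, for any $N$ scenarios $z_j\in\{-1,1\}^n$, the function $\max_j\langle z_j,x\rangle$ equals $n$ on every scenario, while its mean on the cube is at most $\sqrt{2n\log N}$.
The same phenomenon underlies the oracle lower bounds for deterministic volume and width computation \cite{BF}.
For Gaussian data, \cite{Meka} gives a deterministic approximation scheme for the expected maximum of an explicitly listed family of linear functions.
For general norms, the deterministic methods of \cite{DV,Meka} take time at least exponential in the dimension.

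A random vector is $k$-wise independent if every $k$ of its coordinates are independent.
Such vectors can be generated from few random bits \cite{ABI}.
They fool halfspaces \cite{DGJSV} and circuits of constant depth \cite{Baz,Bra}, and their combination with noise is studied in \cite{HLV}.
Generators for intersections of halfspaces were built in \cite{GOWZ,HKM,OST}, and for a class of regular positive spectrahedra in \cite{AY}.
These generators control probabilities of sets described without auxiliary variables.
Applied to the value of a linear program, the bounds for polytopes depend on its number of affine pieces, which can be exponential in the size of the program.

Auxiliary variables are the subject of extension complexity.
A small program gives a small factorization of the duality gap \cite{Yan,FMPTW,GPT}, and the factors can be rescaled to have moderate norms \cite{BDP}.
Entropy arguments that replace the factors by functions of low degree were introduced in \cite{CLRS,LRS} to prove lower bounds for constraint satisfaction problems.
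These papers are the closest to ours in technique.

We prove that polylogarithmic independence preserves the expected value of every Lipschitz function defined by a linear or semidefinite program of polynomial size.
As far as we know, no explicit scenario set of subexponential size was available for this class, even for linear programs.
The result has four features:
(i) the scenarios depend only on the size of the program and the law of the data;
(ii) the marginals are arbitrary, subject to a fourth moment;
(iii) the order of independence does not involve the number of inputs;
and (iv) the error is relative for centered or nonnegative random objectives.

The main new step shows that, after a little noise, every positive semidefinite matrix function is extremely close to a mixture of squares of low degree.
We obtain it by repeatedly extracting a square and leaving a positive semidefinite remainder.
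The passage from an $L^2$ approximation to bounded independence follows the idea of \cite{Baz,Bra}.

Section 2 describes the programs and the random data.
Section 3 contains the main theorem and the approximation by squares.
Section 4 treats an example that limits possible improvements, the deterministic algorithms, and matroid polytopes.
Section 5 discusses what remains open.
Three lemmas are proved in the appendices.

\section{Programs with random data}

A function $f:\R^d\to\R$ is a \emph{value function of size $m$} if
\begin{equation}\label{program}
f(x)=\sup\{\ell(\Lambda,x):\Lambda\in\mathcal A,\ \Lambda\succeq0\},
\end{equation}
where $\mathcal A$ is an affine space of symmetric $m\times m$ matrices and $\ell$ is affine in each argument separately.
Linear programs with $m$ inequalities correspond to diagonal matrices.
Equality constraints are not counted.

In (\ref{program}) the data enter the objective.
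For instance, if a compact convex set $B$ is an affine image of $\{\Lambda\in\mathcal A:\Lambda\succeq0\}$, then its support function $h_B(x)=\max_{u\in B}\langle u,x\rangle$ has size $m$.
We then say that $B$ has a \emph{lift of size $m$}.
A minimization problem with data in the right-hand side takes the form (\ref{program}) by duality, provided that it is linear or strictly feasible.

We assume that $f$ is $G$-Lipschitz for the Euclidean norm $|\cdot|$.
The true data $X$ and the substitute $Z$ are related in one of two ways:
\begin{itemize}
\item[(I)] $X=(X_1,\dots,X_n)$ has independent blocks, of any dimensions, and every set of at most $k$ blocks of $Z$ has the same joint law as the corresponding blocks of $X$;
\item[(II)] $X$ is a standard Gaussian vector, and $Z$ has the same moments as $X$ up to total degree $k$.
\end{itemize}
In both cases we say that $Z$ \emph{matches $X$ to order $k$}. We write
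\[
\mu=\E X,\qquad D=(\E|X-\mu|^4)^{1/4}<\infty,\qquad x^\eps=(1-\eps)x+\eps\mu .
\]

Each case has a noise semigroup $P_tg(x)=\E g(Y_x)$.
In case (I), each block of $Y_x$ independently equals that of $x$ with probability $e^{-t}$, and is otherwise drawn afresh from its marginal law.
Here $\cH_K$ denotes the space of sums of square integrable functions of at most $K$ blocks.
In case (II), $Y_x=e^{-t}x+\sqrt{1-e^{-2t}}X$, and $\cH_K$ is the space of polynomials of degree at most $K$.
We use only the following properties.
\begin{itemize}
\item[(N1)] $P_t$ is a symmetric Markov semigroup for the law of $X$. It acts as multiplication by $e^{-jt}$ on the orthogonal complement of $\cH_{j-1}$ in $\cH_j$, and these spaces span $L^2$. An affine function $\ell$ lies in $\cH_1$, and $P_t\ell(x)=\ell(x^\eps)$ when $e^{-t}=1-\eps$.
\item[(N2)] If $k\ge4K$ and $p,p'\in\cH_{2K}$, then $\E p(Z)p'(Z)=\E p(X)p'(X)$. In particular, $p(Z)$ is well defined almost surely.
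\item[(N3)] If $k\ge4K$, $a\ge0$, and the matrix function $q$ has entries in $\cH_K\cap L^4$, then $P_a(qq^\top)$ has entries in $\cH_{2K}$ and is almost surely positive semidefinite at $Z$.
\end{itemize}
Property (N1) is the Hoeffding or Hermite decomposition.
Property (N2) follows by expanding the product.
For (N3), expand the formula $P_a(qq^\top)(x)=\E\,q(Y_x)q(Y_x)^\top$ term by term.
In case (I), each term depends on at most $2K$ blocks, and so is finite at $Z$ almost surely.

Throughout, $\|\cdot\|_p$ is the $L^p$ norm under the law of $X$, and matrices carry the Frobenius norm $\|\cdot\|_F$.
The letters $C,c$ denote positive absolute constants.

\section{Expected values under bounded independence}

\subsection{The comparison theorem}

\begin{theorem}\label{main}
Let $f$ be a $G$-Lipschitz value function of size $m$, and let $\eps,\delta\in(0,1/2]$.
Suppose that $Z$ matches $X$ to order
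\[
k\ge C\eps^{-3/2}\log^4(m/\delta).
\]
Then
\begin{equation}\label{sandwich}
\E f(Z^\eps)\le\E f(X)+\delta GD,\qquad \E f(X^\eps)\le\E f(Z)+\delta GD .
\end{equation}
In particular,
\begin{equation}\label{additive}
|\E f(Z)-\E f(X)|\le(\eps+\delta)GD .
\end{equation}
\end{theorem}

The dependence on $\delta$ is polylogarithmic, which is what gives relative errors in Section 4.
The proof has two ingredients.
The first is the factorization of the duality gap \cite{FMPTW,GPT}, with a rescaling in the manner of \cite{BDP}.
Appendix A proves the version that we need.

\begin{lemma}\label{factor}
Suppose that $GD=1$. Let $\eta\in(0,1)$ and $w(x)=1+|x-\mu|/D$.
There are affine functions $\ell_v$ and positive semidefinite matrices $\Lambda(v)$, $S(x)$ of order at most $m$, all Borel in $v,x\in\R^d$, such that
\begin{equation}\label{gap}
f(x)-\ell_v(x)=\tr\Lambda(v)S(x),\qquad \ell_v(v)\ge f(v)-\eta,
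\end{equation}
and
\[
\tr S(x)\le2w(x),\qquad \tr\Lambda(v)\le m\,w(v).
\]
\end{lemma}

The second ingredient is proved in Section 3.2.

\begin{theorem}\label{squares}
Let $t\in(0,1]$, $\eta\in(0,1/2]$, $K\ge Ct^{-3/2}\log^4(m/\eta)$ and $k\ge4K$.
Let $M$ be a function with positive semidefinite values of order at most $m$, with $\|\tr M\|_4\le1$.
There is a matrix function $Q$ with entries in $\cH_{2K}$ such that
\[
\|P_tM-Q\|_2\le\eta\qquad\text{and}\qquad Q(Z)\succeq0\ \text{almost surely}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The case $GD=0$ is trivial, so we scale $f$ to have $GD=1$.
Put $e^{-t}=1-\eps$ and $\eta=\delta/(9m)$, and let $K$ be the least integer allowed by Theorem \ref{squares}.
Since $t\ge\eps$, the hypothesis gives $k\ge4K$.
Let $\Pi$ be the orthogonal projection onto $\cH_{2K}$, and write $\widehat g=\Pi P_tg$, entrywise for vectors and matrices.

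For $M$ and $Q$ as in Theorem \ref{squares}, we have $\widehat M-Q=\Pi(P_tM-Q)$.
By (N2), $\E\|\widehat M(Z)-Q(Z)\|_F^2\le\eta^2$.
Hence every positive semidefinite random matrix $W$, however it depends on $Z$, satisfies
\begin{equation}\label{positive}
\E\tr W\widehat M(Z)\ge-\eta\,\bigl(\E(\tr W)^2\bigr)^{1/2},
\end{equation}
provided that the right side is finite.
We also note that $\|w\|_4\le2$, $\E w(Z)^2\le4$ and $w(x^\eps)\le w(x)$.

\emph{First inequality.}
Apply $\Pi P_t$ to (\ref{gap}) in the variable $x$, and evaluate at $Z$. By (N1) and (N2),
\[
\widehat f(Z)-\ell_v(Z^\eps)=\tr\Lambda(v)\widehat S(Z)
\]
almost surely, for each $v$.
This identity is linear in $(1,\ell_v,\Lambda(v))$, which ranges over a finite-dimensional space.
It therefore holds almost surely for all $v$ at once, and we may take $v=Z^\eps$.
We have $\E\widehat f(Z)=\E f(X)$.
Inequality (\ref{positive}), with $M=S/4$ and $W=\Lambda(Z^\eps)$, gives
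\[
\E f(X)-\E f(Z^\eps)+\eta\ge-8m\eta .
\]

\emph{Second inequality.}
Write $\ell_{y^\eps}(x)=\alpha(y)+\langle\beta(y),x\rangle$ and $L(y)=\Lambda(y^\eps)$.
An affine minorant of $f$ has slope at most $G$, so $\beta$ is bounded and $\alpha$ grows at most linearly.
Put $v=y^\eps$ in (\ref{gap}), apply $\Pi P_t$ in the variable $y$, and evaluate at $Z$:
\[
f(x)-\widehat\alpha(Z)-\langle\widehat\beta(Z),x\rangle=\tr\widehat L(Z)S(x).
\]
As before, this holds almost surely for all $x$ at once, and we take $x=Z$.
By (N2) and the self-adjointness of $\Pi$ and $P_t$,
\[
\E\bigl[\widehat\alpha(Z)+\langle\widehat\beta(Z),Z\rangle\bigr]
=\E\bigl[\alpha(X)+\langle\beta(X),X^\eps\rangle\bigr]\ge\E f(X^\eps)-\eta .
\]
Inequality (\ref{positive}), with $M=L/(2m)$ and $W=S(Z)$, gives
\[
\E f(Z)-\E f(X^\eps)+\eta\ge-8m\eta .
\]

This proves (\ref{sandwich}).
Both $\E|X-X^\eps|$ and $\E|Z-Z^\eps|$ are at most $\eps D$, so (\ref{additive}) follows.
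\end{proof}

\subsection{Approximation by squares}

The next lemma removes half of the trace of a matrix function as a smoothed square.
The remainder is again positive semidefinite, so the step can be repeated.
The proof is in Appendix B.

\begin{lemma}\label{halving}
Let $\theta>0$ and $\gamma\in(0,1)$, and let $J\ge2\log(m/\gamma)$ be an integer.
Let $s$ be an $m\times m$ matrix function with $0\preceq s\preceq I$.
There are $a\ge0$ and matrix functions $0\preceq b\preceq I$ and $0\preceq r\preceq I$ such that
\[
P_{J\theta}s=P_a\bigl[(P_\theta b)^2\bigr]+r,\qquad
\E\tr r(X)\le\max\bigl\{\gamma,\tfrac12\E\tr s(X)\bigr\}.
\]
\end{lemma}

To approximate $(P_\theta b)^2$ in $L^2$, we must approximate $P_\theta b$ in $L^4$.
The orthogonal projection is not adequate for this.
We use instead a complex analytic argument of the kind applied to tail spaces in \cite{MN}, given in Appendix C.

\begin{lemma}\label{jackson}
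For real $g\in L^4$, $\theta\in(0,1]$ and an integer $K\ge1$, there is a real $q\in\cH_K\cap L^4$ with
\[
\|P_\theta g-q\|_4\le2\exp(-K\theta^{3/2}/12)\,\|g\|_4 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{squares}]
Put $R=4/\eta$ and $s_0=R^{-1}M\,\mathbf 1\{\tr M\le R\}$.
Then $\tr s_0\le1$ and
\[
\|M-Rs_0\|_2^2\le\E\bigl[(\tr M)^2\,\mathbf 1\{\tr M>R\}\bigr]\le R^{-2}=(\eta/4)^2 .
\]
Choose
\[
\gamma=R^{-4},\qquad J=\lceil2\log(m/\gamma)\rceil,\qquad T=\lceil\log_2(1/\gamma)\rceil,\qquad\theta=\frac{t}{JT}.
\]
Apply Lemma \ref{halving} to $s_0$, then to the remainder, and so on, $T$ times in all.
The semigroup property gives
\[
P_ts_0=\sum_{i=1}^TP_{a_i}\bigl[(P_\theta b_i)^2\bigr]+s_T,
\]
with $a_i\ge0$, $0\preceq s_T\preceq I$ and $\E\tr s_T(X)\le\gamma$.
Since $\|s_T\|_F^2\le\tr s_T$, we have $R\|s_T\|_2\le R\sqrt\gamma=\eta/4$.

Let $\xi=\eta/(6RTm)$.
The entries of $b_i$ are bounded by one.
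By Lemma \ref{jackson}, there is a matrix function $q_i$ with entries in $\cH_K\cap L^4$ and $\|q_i-P_\theta b_i\|_4\le m\xi$, provided that
\[
K\ge12\,\theta^{-3/2}\log(2/\xi).
\]
Each of $J$, $T$ and $\log(2/\xi)$ is $O(\log(m/\eta))$, so this follows from the hypothesis on $K$.
Writing $e_i=q_i-P_\theta b_i$ and using $0\preceq P_\theta b_i\preceq I$, we get
\[
\|q_iq_i^\top-(P_\theta b_i)^2\|_2\le2\|e_i\|_2+\|e_i\|_4^2\le3m\xi .
\]
Set $Q=R\sum_iP_{a_i}(q_iq_i^\top)$.
By (N3), $Q$ has the required degree and positivity.
Finally,
\[
\|P_tM-Q\|_2\le\eta/4+\eta/4+3RTm\xi=\eta .\qedhere
\]
\end{proof}

\section{Applications}

We begin with an artificial example that shows how much independence is necessary.
We then turn to deterministic algorithms, and finally to lower bounds on the size of lifts.

\subsection{An artificial example}

Let $H$ be the binary entropy function, and let $\eps<1/8$ satisfy $H(4\eps)\le1/16$.
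Fix an integer $r\ge\log_2(1/\eps)$ and put $n=\lfloor r/(2H(4\eps))\rfloor$, so that $n\ge8r$.
By the Gilbert--Varshamov bound, some binary linear code of length $n$ and dimension $r$ has minimum distance greater than $n/4$.
Let $\mathcal C\subset\{-1,1\}^n$ be its dual code.
A uniform element $Z$ of $\mathcal C$ matches a uniform element $X$ of the cube to order $\lfloor n/4\rfloor$.

The words of $\mathcal C$ are the source-to-sink paths in a layered network whose nodes record the partial syndrome.
Hence the convex hull of $\mathcal C$ has a lift of size $m\le2^{r+1}n$, and $\log m=O(r)$.
Its support function $f$ has $G=\sqrt n$, and $D=\sqrt n$.

Now $f(Z)=n$.
The Hamming distance from $X$ to $\mathcal C$ is at most $4\eps n$ with probability at most $2^{H(4\eps)n-r}\le1/2$.
Therefore $\E f(Z)-\E f(X)\ge4\eps GD$.
It follows that (\ref{additive}) with $\delta=\eps$ requires
\[
k\ge\frac{c\log m}{\eps\log(1/\eps)},
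\]
even for linear programs and uniform bits.

\subsection{Deterministic approximation schemes}

For random objectives, Theorem \ref{main} gives a relative error.

\begin{corollary}\label{relative}
Let $B\subset\R^n$ have a lift of size $m$.
Let $X$ have independent real coordinates with $\|X_i\|_4\le\kappa\,\E|X_i|<\infty$, where $\kappa\ge1$.
Assume that either (a) $\E X=0$, or (b) $X\ge0$ and $B\subset\R^n_+$.
If $\eps\in(0,1/2]$ and $Z$ matches $X$ to order $k\ge C\eps^{-3/2}\log^4(mn\kappa/\eps)$, then
\[
|\E h_B(Z)-\E h_B(X)|\le\eps\,\E h_B(X).
\]
\end{corollary}

\begin{proof}
Discard the coordinates that vanish almost surely.
Rescale the others, and $B$ inversely, so that $\E|X_i|$ has a common value $\sigma$.
In case (II) no rescaling is needed.
Then $D\le2\kappa\sigma\sqrt n$.

In case (b), $\E h_B(X)\ge\sigma u_i$ for all $u\in B$ and all $i$.
In case (a), translate $B$ to contain the origin, which changes neither expectation.
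By Jensen's inequality,
\[
\E h_B(X)\ge\E h_B(X_ie_i)=\frac\sigma2\Bigl(\max_{u\in B}u_i-\min_{u\in B}u_i\Bigr)\ge\frac\sigma2\max_{u\in B}|u_i| ,
\]
where $e_i$ is the $i$th coordinate vector.
In both cases $G=\max_{u\in B}|u|$ satisfies $GD\le4\kappa n\,\E h_B(X)$.
Also $h_B(x^\rho)\ge(1-\rho)h_B(x)$ for $\rho\in(0,1)$.
Apply (\ref{sandwich}) with $\rho=\eps/4$ in place of $\eps$ and with $\delta=\rho/(4\kappa n)$. This gives
\[
(1-2\rho)\,\E h_B(X)\le\E h_B(Z)\le\frac{1+\rho}{1-\rho}\,\E h_B(X).\qedhere
\]
\end{proof}

Suppose that each block $X_i$ is uniform on a list of $q\ge n$ values, repetitions allowed, with $q$ a power of two.
Index the lists by the field $\mathbb F_q$.
Evaluating a uniform polynomial of degree less than $k$ at $n$ distinct points gives a vector $Z$ that matches $X$ to order $k$ \cite{ABI}.
Its $q^k$ equally likely scenarios can be listed deterministically.

\subsubsection{Two-stage stochastic programs}

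Consider minimizing $c(y)+\E f_y(X)$ over first-stage decisions $y$.
Suppose that each recourse cost $f_y$ is a $G$-Lipschitz value function of size $m$.
The same scenarios satisfy (\ref{additive}) for every $y$.
Hence an optimal decision for an explicit list of
\[
\exp\bigl(O(\eps^{-3/2}\log^4(m/\eps)\log q)\bigr)
\]
scenarios is within $4\eps GD$ of the true optimum.
When both stages are linear, it is found by solving one linear program of quasi-polynomial size, for each fixed $\eps$.

\subsubsection{Project duration and mean width}

The duration of a project is the longest source-to-sink path in an acyclic network with $n$ arcs.
It is the support function of the unit flow polytope, which has a lift of size $n$.
For independent nonnegative arc times given by lists as above, we may take $\kappa=q$.
Corollary \ref{relative} then gives the expected duration within a factor $1\pm\eps$, from $\exp(O(\eps^{-3/2}\log^5(q/\eps)))$ longest path computations.

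The Gaussian mean width of $B$ is $\E h_B(X)$ for a standard Gaussian $X$.
Replace each coordinate by a symmetric variable that is uniform on $q=\operatorname{poly}(n/\eps)$ values and within $\eps/n$ of it in $L^1$.
By the bound on $|u_i|$ in the proof of Corollary \ref{relative}, this changes the mean width by a factor $1\pm O(\eps)$.
Thus the mean width of any set with a lift of size $m$ is obtained within a factor $1\pm\eps$ from
\[
\exp\bigl(O(\eps^{-3/2}\log^5(mn/\eps))\bigr)
\]
linear optimizations, in directions fixed in advance.
The lift need not be known.
In particular, this is a deterministic quasi-polynomial approximation scheme for polytopes given by inequalities.

\subsection{Explicit matroid polytopes}

Counting arguments show that some matroid polytopes have no small linear lift \cite{Rot}, and that some $0/1$ polytopes have no small semidefinite lift \cite{BDP}.
Finding explicit matroids of this kind is raised as a problem in \cite{Rot,GJW}.
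Theorem \ref{main} supplies them.
The matroids are of the type studied in \cite{BH}, with the special sets taken from a Reed--Solomon code.

Let $q\ge100$ be prime, $r=\lfloor q/10\rfloor$ and $b=\lceil3q/5\rceil$.
The ground set is $\mathbb F_q^2$, with $N=q^2$ elements.
For a polynomial $p$ of degree less than $r$, let $A_p$ be its graph.
Call a set $U$ independent if $|U|\le q$ and $|U\cap A_p|\le b$ for every $p$.
This can be tested in polynomial time by list decoding \cite{Sud}.

\begin{corollary}
These sets form a matroid.
Let $B$ be the convex hull of their indicator vectors.
Every lift of a compact convex set $B'$ with $B\subset B'\subset1.1B$ has size at least $c\exp(cN^{1/8})$.
\end{corollary}

\begin{proof}
Let $U,V$ be independent with $|U|<|V|$.
Two distinct graphs share fewer than $r$ points, and $2b-r>q$.
So at most one $p$ has $|U\cap A_p|=b$.
If there is none, any element of $V\setminus U$ can be added to $U$.
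If there is one, then $|V\setminus A_p|\ge|V|-b>|U\setminus A_p|$, and an element of $V\setminus(U\cup A_p)$ can be added.
This is the exchange axiom.

Let $X$ be the indicator of the graph of a uniform function $\mathbb F_q\to\mathbb F_q$, with one block for each argument.
Let $Z$ be the indicator of $A_p$ for a uniform $p$.
Then $Z$ matches $X$ to order $r$, and $h_{B'}(Z)\le1.1b\le0.68q$.
The random graph is dependent with probability at most $q^r2^qq^{-b}\le1/10$, so $\E h_{B'}(X)\ge0.9q$.
Here we may take $G=1.1\sqrt q$, and $D\le\sqrt q$.
The two expectations therefore differ by at least $GD/5$.
By (\ref{additive}) with $\eps=\delta=1/20$, a lift of size $m$ must satisfy $r\le C\log^4(20m)$.
\end{proof}

\section{Conclusions}

We have shown that independence of order $O(\eps^{-3/2}\log^4(m/\eps))$ preserves the expected value of any Lipschitz program of size $m$, up to an error $\eps GD$.
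The proof has two parts:
(i) duality expresses the optimality gap through positive semidefinite factors; and
(ii) after slight noise, these factors are close to mixtures of low-degree squares, which remain positive under bounded independence.

The order of independence is determined only up to a polynomial, since the lower bound of Section 4.1 is nearly linear in $\log m$ and in $1/\eps$.
The algorithms are quasi-polynomial, and we do not know whether polynomial time is possible for fixed $\eps$.
Our results concern expected values, and make no claim about the probability that the optimal value exceeds a given threshold.

\section*{Appendix A: Proof of Lemma \ref{factor}}

The feasible set in (\ref{program}) is nonempty because $f$ is finite.
A feasible matrix of maximal rank has a range that contains the range of every feasible matrix.
Restricting to that subspace, we may assume that some feasible matrix is positive definite.
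By strong duality the dual optimum is then attained.
That is, for every $x$ there is $S(x)\succeq0$ with
\[
f(x)-\ell(\Lambda,x)=\tr\Lambda S(x)\qquad\text{for all }\Lambda\in\mathcal A .
\]
For each $v$, choose a feasible $\Lambda(v)$ that is optimal at $v$ up to $\eta$, and put $\ell_v=\ell(\Lambda(v),\cdot)$.
Both choices can be made semialgebraic, and hence Borel.
This gives (\ref{gap}).
Since $\ell_v\le f$, the slope of $\ell_v$ is at most $G=1/D$. Therefore
\begin{equation}\label{product}
\tr\Lambda(v)S(x)\le\eta+2G|x-v|\le2w(v)w(x).
\end{equation}

We now modify the matrices without changing these traces.
First compress every $\Lambda(v)$ to the span of the ranges of the matrices $S(x)$.
A finite sum of the latter is positive definite on this span.
So (\ref{product}) shows that the compressed matrices $\Lambda(v)/w(v)$ form a bounded set.
Next compress every $S(x)$ to the span $E$ of the ranges of the new matrices $\Lambda(v)$.
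If $E=\{0\}$, all the traces vanish and we take zero matrices.

Otherwise the closed convex hull $\mathcal K$ of the matrices $\Lambda(v)/w(v)$ is compact and contains a matrix that is positive definite on $E$.
Let $\Lambda_*$ maximize the determinant on $\mathcal K$.
Differentiating $\log\det$ along segments from $\Lambda_*$ gives $\tr\Lambda_*^{-1}\Lambda\le\dim E\le m$ for all $\Lambda\in\mathcal K$.
By (\ref{product}), $\tr\Lambda_*S(x)\le2w(x)$.
The matrices $\Lambda_*^{-1/2}\Lambda(v)\Lambda_*^{-1/2}$ and $\Lambda_*^{1/2}S(x)\Lambda_*^{1/2}$ have the stated properties. \qed

\section*{Appendix B: Proof of Lemma \ref{halving}}

Let $\tau=\E\tr s(X)$.
If $\tau\le\gamma$, take $b=0$ and $r=P_{J\theta}s$.
Otherwise put
\[
h_j=P_{j\theta}s,\qquad\Phi_j=\E\tr\bigl[h_j(X)\log h_j(X)\bigr],\qquad j=0,\dots,J .
\]
We have $0\preceq h_j\preceq I$ and $\E\tr h_j(X)=\tau$.
Jensen's inequality, applied to the eigenvalues, gives $-\tau\log(m/\tau)\le\Phi_j\le0$.
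Hence some $j<J$ satisfies
\[
\Phi_j-\Phi_{j+1}\le\tau\log(m/\gamma)/J\le\tau/2 .
\]

For $u\ge0$ and $v>0$, the inequality $\log y\le y-1$ gives
\[
u\log(u/v)-u+v\ge(\sqrt u-\sqrt v)^2 .
\]
Let $U,V$ be positive semidefinite, with the range of $U$ inside that of $V$.
Apply this inequality to each pair of eigenvalues, multiply by the squared inner product of the corresponding unit eigenvectors, and sum.
Pairs with $v=0$ contribute nothing. We obtain
\begin{equation}\label{klein}
\tr\bigl[U\log U-U\log V-U+V\bigr]\ge\|U^{1/2}-V^{1/2}\|_F^2 .
\end{equation}

Let $Y$ be obtained from $X$ by noise of duration $\theta$.
Then $Y$ has the law of $X$, and $h_{j+1}(X)=\E[h_j(Y)\mid X]$.
In particular, the range of $h_j(Y)$ lies in that of $h_{j+1}(X)$ almost surely.
Use (\ref{klein}) with $U=h_j(Y)$ and $V=h_{j+1}(X)$.
The expectation of the left side is $\Phi_j-\Phi_{j+1}$.
With $b=h_j^{1/2}$, it follows that
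\[
\E\|b(Y)-P_\theta b(X)\|_F^2\le\E\|b(Y)-h_{j+1}(X)^{1/2}\|_F^2\le\tau/2,
\]
because $P_\theta b(X)=\E[b(Y)\mid X]$ is the best mean square predictor of $b(Y)$ from $X$.

Consider the conditional variance
\[
r_0(X)=h_{j+1}(X)-(P_\theta b(X))^2=\E\bigl[(b(Y)-P_\theta b(X))^2\mid X\bigr].
\]
It satisfies $0\preceq r_0\preceq h_{j+1}\preceq I$ and $\E\tr r_0(X)\le\tau/2$.
Take $a=(J-j-1)\theta$ and $r=P_ar_0$. \qed

\section*{Appendix C: Proof of Lemma \ref{jackson}}

We use the following theorem of \cite{LP}.
For $1<p<\infty$, a symmetric Markov semigroup extends analytically to contractions $P_z$ of complex $L^p$ in the sector
\[
|\arg z|<\frac\pi2-\arctan\frac{|p-2|}{2\sqrt{p-1}} .
\]
For $p=4$ this is the sector $|\arg z|<\pi/3$.

Assume that $\|g\|_4=1$.
Let $F(z)$ be the class of $P_zg$ in the quotient of complex $L^4$ by the closed subspace of its elements that lie in the complex span of $\cH_K$.
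Then $F$ is analytic in the sector, and $\|F\|\le1$ there.

Let $g=\sum_jg_j$ be the orthogonal decomposition in (N1), so that $P_zg=\sum_je^{-jz}g_j$ in $L^2$.
Every $\zeta$ with $0<|\zeta|<e^{-2}$ equals $e^{-z}$ for some $z$ with $\operatorname{Re}z>2$ and $|\operatorname{Im}z|\le\pi$.
Such a $z$ lies in the sector, because $\pi<2\sqrt3$.
Thus $\zeta\mapsto\sum_j\zeta^jg_j$ is analytic with values in $L^4$, and bounded by one, on this punctured disc.
The singularity at zero is removable, and comparison in $L^2$ shows that the Taylor coefficients are the $g_j$.
In the quotient, the coefficients with $j\le K$ vanish.
The Schwarz lemma therefore gives
\[
\|F(z)\|\le e^{-2K}\qquad\text{when }\operatorname{Re}z=4,\ |\arg z|<\pi/3 .
\]

Consider $\exp(Kz^{3/2}/12)F(z)$ on the open triangle $|\arg z|<\pi/3$, $\operatorname{Re}z<4$.
On the two slanted sides, $\operatorname{Re}z^{3/2}=0$.
On the vertical side, $\operatorname{Re}z^{3/2}\le8^{3/2}<24$.
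So the norm of this function has upper limit at most one at every boundary point.
By the maximum principle,
\[
\|F(\theta)\|\le\exp(-K\theta^{3/2}/12).
\]
By the definition of the quotient norm, some $q$ in the subspace is within twice this bound of $P_\theta g$.
Its real part satisfies the lemma. \qed

\end{document}
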